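\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tens}{\otimes}
\newcommand{\vtens}{\mathbin{\bar\otimes}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uu}{\mathrm{u}}
\newcommand{\hh}[1]{\widehat{#1}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\is}[2]{\langle #1\,|\,#2\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sA}{\mathsf{A}}
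\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Equivalence of the definitions of a closed quantum subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed quantum subgroup in the sense of Woronowicz is closed in the sense of Vaes. The two definitions therefore agree for all locally compact quantum groups, which settles a problem of Daws, Kasprzak, Skalski and So{\l}tan. More generally, if one non-zero coefficient of a bicharacter vanishes at infinity, then all its coefficients belong to the Fourier algebra. We also prove that every quantum group defined by a modular multiplicative unitary has Haar weights. Consequently the equivalence holds for these quantum groups as well.
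\end{abstract}

\maketitle

\section{Introduction}

A continuous homomorphism $H\to G$ of locally compact groups is a closed embedding exactly when it induces a surjection $\C_0(G)\to\C_0(H)$. This is also exactly when it induces a normal embedding of the group von Neumann algebras. Both descriptions make sense for locally compact quantum groups. The second was adopted by Vaes \cite{Vaes}, and the theory of induction and homogeneous spaces rests on it. The first, in a form proposed by Woronowicz, is the natural one for $\C^*$-algebras.

The two definitions were compared by Daws, Kasprzak, Skalski and So{\l}tan in \cite{DKSS}. They showed that a Vaes-closed subgroup is Woronowicz-closed. They obtained the converse for classical groups and their duals, for compact subgroups, and for subgroups of discrete quantum groups. They expected the converse to hold for regular or semi-regular quantum groups, and conjectured that it fails in general. Later Daws proved that the intrinsic group is Vaes-closed \cite[Theorem 5.5]{Daws}, which covers classical subgroups of quantum groups. Kitamura treated discrete subgroups of quantum doubles of compact quantum groups \cite[Proposition 3.5]{Kit}. The most general result known to us is due to Kasprzak, Khosravi and So{\l}tan \cite{KKS}: a Woronowicz-closed subgroup is Vaes-closed provided that its action on the ambient quantum group is integrable. The two notions are still kept apart in current work, see e.g.~\cite{GHN}.

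We show that the converse holds with no additional hypothesis (Theorem \ref{main}). In particular it holds for the non-semi-regular quantum groups of \cite{BSV}, and the conjecture of \cite{DKSS} is false. The result follows from a theorem on arbitrary homomorphisms $\HH\to\GG$ (Theorem \ref{proper}). As soon as one non-zero element of the Fourier algebra of $\GG$ restricts to a non-zero element of $\C_0(\HH)$, the dual homomorphism extends to a normal map $L^\infty(\hh\HH)\to L^\infty(\hh\GG)$.

The definitions can also be stated for quantum groups given by modular multiplicative unitaries \cite{mu,SW1,SW2}, where Haar weights are not assumed. It is pointed out in \cite{DKSS} that the gap between this setting and that of Kustermans and Vaes \cite{KV,KVvN} resembles the gap between the two kinds of subgroups. We close it too: every modular multiplicative unitary gives a quantum group with Haar weights (Theorem \ref{haar}). Their existence was known in the commutative, compact and discrete cases \cite{BS}. A trace formula of Van Daele and Woronowicz \cite{VD1,WorHaar} yields them in many examples, but its finiteness has to be checked case by case. The general problem is discussed in \cite[Section 5.5]{VD2}.

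Both proofs start from the fact that manageability turns certain slices of a multiplicative unitary into Hilbert--Schmidt operators (Lemma \ref{HS}). A similar use of manageability occurs in \cite[Section 2]{MRW}. In the first proof an eigenvector of such an operator plays the role of a measure $\mu$ on the dual group satisfying $\mu\le\mu*\nu$. We iterate this inequality, splitting the convolution into a smoothing part and a small part, in the spirit of Lasota and Yorke \cite{LY}. This turns vanishing at infinity into decay at a polynomial rate. A product of sufficiently many coefficients is then square integrable, and we finish as in Godement's theorem on square integrable positive definite functions \cite{God}. The second proof is a noncommutative counterpart of Mackey's passage from a quasi-invariant measure to an invariant one \cite{Mackey}.

The paper is organized as follows. The rest of this section recalls what we need about multiplicative unitaries, locally compact quantum groups and their homomorphisms. Section \ref{Coeff} contains the analysis of coefficients of bicharacters, and Section \ref{Sub} applies it to closed quantum subgroups. Section \ref{Haar} constructs the Haar weights; the construction does not use Sections \ref{Coeff} and \ref{Sub}.

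\subsection{Multiplicative unitaries}\label{MU}

Scalar products are linear in the second variable and $\omega_{\alpha,\beta}(x)=\is{\alpha}{x\beta}$. The conjugate of a Hilbert space $\sH$ is denoted by $\overline\sH$.

A unitary $W\in\B(\sH\tens\sH)$ with $W_{23}W_{12}=W_{12}W_{13}W_{23}$ is \emph{manageable} if there are an injective positive self-adjoint operator $Q$ on $\sH$ and a unitary $\Wt$ on $\overline\sH\tens\sH$ such that $W$ commutes with $Q\tens Q$ and
\begin{equation}\label{man}
\is{\alpha\tens\xi}{W(\zeta\tens\beta)}=\is{\bar\zeta\tens Q\xi}{\Wt(\bar\alpha\tens Q^{-1}\beta)}
\end{equation}
for $\alpha,\zeta\in\sH$, $\xi\in\D(Q)$ and $\beta\in\D(Q^{-1})$. It is \emph{modular} if the same holds with $Q\tens Q$ replaced by $\hh Q\tens Q$ for some injective positive self-adjoint $\hh Q$. We use the following facts about a manageable $W$. They are taken from \cite[Theorems 1.5 and 1.6]{mu}, \cite[Proposition 2.2 and Theorem 2.3]{SW1} and, for (W4), \cite[Section 2]{MRW}.

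\begin{itemize}
\item[(W1)] The norm closures $\sA$ of $\{(\omega\tens\id)W\}$ and $\hh\sA$ of $\{(\id\tens\omega)W\}$, where $\omega\in\B(\sH)_*$, are non-degenerate $\C^*$-algebras. The formula $\Delta(x)=W(x\tens1)W^*$ defines a comultiplication on $\sA$ and on $\sM=\sA''$.
\item[(W2)] The formula $\tau_t(x)=Q^{2it}xQ^{-2it}$ defines automorphisms of $\sM$. There is a normal involutive anti-automorphism $R$ of $\sM$, commuting with $\tau$, such that $\Delta\circ R=(R\tens R)\circ\Delta^{\mathrm{op}}$. The antipode $R\circ\tau_{i/2}$ maps $(\omega\tens\id)(U)$ to $(\omega\tens\id)(U^*)$ for every \emph{representation} $U$. By this we mean a unitary $U\in\B(\sK)\vtens\sM$ with $(\id\tens\Delta)U=U_{12}U_{13}$; the unitary $W$ itself is one.
\item[(W3)] We have $\Wt\in\B(\overline\sH)\vtens\sM$, and $(\omega_{\overline{Q\alpha},\bar\zeta}\tens\id)\Wt=(\omega_{Q\zeta,\alpha}\tens\id)W$ for $\alpha,\zeta\in\D(Q)$.
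\item[(W4)] If $x\in\sM$ and $\Delta(x)=x\tens1$, then $x$ is a scalar.
\end{itemize}

We call $\phi\in\sM_*$ \emph{entire} if $t\mapsto\phi\circ\tau_t$ extends to an entire function $z\mapsto\phi_z$. Such functionals are norm dense. Put $\bar\phi(x)=\overline{\phi(x^*)}$ and, for entire $\phi$, put $\phi^\sharp=(\bar\phi)_{i/2}\circ R$. By (W2),
\begin{equation}\label{sharp}
\bigl((\id\tens\phi)U\bigr)^*=(\id\tens\phi^\sharp)U
\end{equation}
for every representation $U$.

For $\alpha,\beta\in\sH$ we define $T_{\alpha,\beta}\in\B(\sH)$ by
\[
T_{\alpha,\beta}\,\zeta=(\langle\alpha|\tens1)W(\zeta\tens\beta).
\]

\begin{lemma}\label{HS}
For $\alpha\in\sH$ and $\beta\in\D(Q^{-1})$ there is a Hilbert--Schmidt operator $K_{\alpha,\beta}$ such that $T_{\alpha,\beta}=QK_{\alpha,\beta}$. If $\sE\subset\D(Q^{-1})$ and $Q^{-1}\sE$ is dense in $\sH$, then the operators $K_{\alpha,\beta}$ with $\beta\in\sE$ span a dense subspace of the Hilbert--Schmidt class.
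\end{lemma}

\begin{proof}
The space $\overline\sH\tens\sH$ is unitarily identified with the Hilbert--Schmidt class by sending a vector $s$ to the operator $\zeta\mapsto(\langle\bar\zeta|\tens1)s$. Let $K_{\alpha,\beta}$ correspond to $\Wt(\bar\alpha\tens Q^{-1}\beta)$. Then \eqref{man} reads $\is{\xi}{T_{\alpha,\beta}\zeta}=\is{Q\xi}{K_{\alpha,\beta}\zeta}$ for $\xi\in\D(Q)$, which gives the first claim. The second follows because $\Wt$ is unitary.
\end{proof}

\subsection{Locally compact quantum groups}

We follow the conventions of \cite{DKSS,MNW}, so that $W^\GG$ is the Kac--Takesaki operator of the right Haar weight of $\GG$. It is manageable, with $\sA=\C_0(\GG)$, $\sM=L^\infty(\GG)$ and $\hh\sA=\C_0(\hh\GG)$. The facts (W1)--(W4) hold for it without any separability assumption \cite{KV}. Our $\tau_t$ is the automorphism called $\tau_{-t}$ in \cite{KV}. By (W4) applied to $\hh\GG$,
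\begin{equation}\label{triv}
L^\infty(\hh\GG)\cap\C_0(\GG)'=\CC1.
\end{equation}
We write $L^1(\GG)$ for the predual of $L^\infty(\GG)$. The \emph{Fourier algebra} of $\GG$ is
\[
\cA_\GG=\{(\omega\tens\id)W^\GG\mid\omega\in L^1(\hh\GG)\}.
\]

Let $\psi$ be the right Haar weight, $\sigma$ its modular group and $\eta$ its GNS map. The domain of $\eta$ is the left ideal $\fN=\{x\mid\psi(x^*x)<\infty\}$, and we put $\|x\|_2=\|\eta(x)\|$. The following facts are standard \cite{KV,KVvN,MNW,Tak}.

\begin{itemize}
\item[(H1)] The space $\fN\cap\C_0(\GG)$ is norm dense in $\C_0(\GG)$. The sets $\{x\in\fN\mid\|x\|_2\le C\}$ are $\sigma$-weakly closed.
\item[(H2)] For $x\in\fN$ and $y\in L^\infty(\GG)$ we have $\|yx\|_2\le\|y\|\|x\|_2$. If $y\in\D(\sigma_{i/2})$, then $xy\in\fN$ and $\|xy\|_2\le\|\sigma_{i/2}(y)\|\|x\|_2$.
\item[(H3)] For $x\in\fN$ and $\phi\in L^1(\GG)$ we have $\eta\bigl((\id\tens\phi)\Delta(x)\bigr)=\bigl((\id\tens\phi)W^\GG\bigr)\eta(x)$.
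\item[(H4)] The groups $\sigma$ and $\tau$ commute, $\Delta\circ\sigma_t=(\sigma_t\tens\tau_t)\circ\Delta$, and $\psi\circ\tau_t=\nu^t\psi$ for some $\nu>0$.
\end{itemize}

For $\theta\in L^1(\GG)$ let
\[
\|\theta\|_{(2)}=\sup\{|\theta(x)|\mid x\in\fN,\ \|x\|_2\le1\}.
\]
By (H2) this is finite on a dense subspace of $L^1(\GG)$.

Let $g_r$ be the probability density on $\mathbb R$ proportional to $e^{-rt^2}$, and put
\[
E_r(x)=\int g_r(t)\tau_t(x)\,dt,\qquad D_r(x)=\int g_r(t)\sigma_t(x)\,dt.
\]
These are normal contractions, and $D_rE_r(x)\to x$ strongly as $r\to\infty$. Both maps preserve $\fN$ and are bounded for $\|\cdot\|_2$. Moreover $D_r(x)\in\D(\sigma_{i/2})$, the functional $\theta\circ E_r$ is entire, and
\begin{equation}\label{gauss}
\|\sigma_{i/2}(D_r(x))\|\le e^{r/4}\|x\|,\qquad\|(\theta\circ E_r)^\sharp\|\le e^{r/4}\|\theta\|.
\end{equation}

\subsection{Homomorphisms of locally compact quantum groups}\label{hom}

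The material of this subsection comes from \cite{Kus,MRW} and is summarized in \cite[Section 1]{DKSS}. Let $\Lambda_\GG\colon\C_0^\uu(\GG)\to\C_0(\GG)$ be the reducing morphism and $\WW^\GG\in\M(\C_0^\uu(\hh\GG)\tens\C_0^\uu(\GG))$ the universal bicharacter. The slices $(\omega\circ\Lambda_{\hh\GG}\tens\id)\WW^\GG$ with $\omega\in L^1(\hh\GG)$ form a dense subspace of $\C_0^\uu(\GG)$. The same is true on the other leg.

A homomorphism from $\HH$ to $\GG$ is given by a morphism $\pi\in\Mor(\C_0^\uu(\GG),\C_0^\uu(\HH))$ intertwining the comultiplications. Its dual $\hh\pi$ is determined by $(\id\tens\pi)\WW^\GG=(\hh\pi\tens\id)\WW^\HH$. Put $\varpi=\Lambda_{\hh\GG}\circ\hh\pi$. The associated \emph{bicharacter}
\[
V=(\Lambda_{\hh\GG}\tens\Lambda_\HH\circ\pi)\WW^\GG=(\varpi\tens\Lambda_\HH)\WW^\HH\in\M(\C_0(\hh\GG)\tens\C_0(\HH))
\]
is a representation of $\HH$ on $L^2(\GG)$, and it satisfies
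\begin{equation}\label{pent}
V_{13}V_{23}=(W^\GG_{12})^*V_{23}W^\GG_{12},\qquad V_{13}W^\HH_{23}=V_{12}^*W^\HH_{23}V_{12}.
\end{equation}
It is invariant under the scaling groups \cite[Section 3]{MRW}. If $Q$ is the operator associated with $W^\GG$, this means that
\begin{equation}\label{tauV}
(\id\tens\tau^\HH_t)V=(Q^{-2it}\tens1)V(Q^{2it}\tens1).
\end{equation}

For normal functionals $\omega$ on $\B(L^2(\GG))$ and $\theta$ on $L^\infty(\HH)$ we write
\[
c(\omega)=(\omega\tens\id)V,\qquad c_{\alpha,\beta}=c(\omega_{\alpha,\beta}),\qquad v(\theta)=(\id\tens\theta)V.
\]
The elements $c(\omega)$ are the \emph{coefficients} of $V$. They form a space $\cC_V$, which is the restriction of $\cA_\GG$ to $\HH$. Since slices of $\WW^\HH$ are dense in $\C_0^\uu(\hh\HH)$, we have
\begin{equation}\label{crit}
c(\omega)\in\cA_\HH\quad\Longleftrightarrow\quad\omega\circ\varpi\in L^1(\hh\HH)\circ\Lambda_{\hh\HH}.
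\end{equation}
The space on the right is an isometric, hence closed, copy of $L^1(\hh\HH)$ in $\C_0^\uu(\hh\HH)^*$.

\section{Coefficients of bicharacters}\label{Coeff}

In this section we fix a homomorphism from $\HH$ to $\GG$ with bicharacter $V$. We prove that if $\cC_V$ contains a non-zero element of $\C_0(\HH)$, then $\cC_V\subset\cA_\HH$. The symbols $\sH=L^2(\GG)$, $W=W^\GG$, $Q$ and $T_{\alpha,\beta}$ refer to $\GG$. The symbols $\Delta$, $\tau$, $\sigma$, $\fN$, $E_r$ and $D_r$ refer to $\HH$.

By \eqref{pent} the space $\cC_V$ is an algebra:
\begin{equation}\label{prod}
c(\omega')c(\omega)=c(\omega''),\qquad\text{where }\ \omega''(y)=(\omega'\tens\omega)\bigl(W^*(1\tens y)W\bigr).
\end{equation}
As $V$ is a representation, we also have
\begin{equation}\label{transl}
(\theta\tens\id)\Delta(c(\omega))=c\bigl(\omega(v(\theta)\,\cdot)\bigr),\qquad(\id\tens\theta)\Delta(c(\omega))=c\bigl(\omega(\cdot\,v(\theta))\bigr).
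\end{equation}

\begin{proposition}\label{dich}
Let $\cJ$ be either $\C_0(\HH)$ or $\cA_\HH$. If $\cJ$ contains a non-zero coefficient of $V$, then $\cC_V\subset\cJ$.
\end{proposition}

\begin{proof}
The subspace $I=\{\omega\in\B(\sH)_*\mid c(\omega)\in\cJ\}$ is norm closed; for $\cJ=\cA_\HH$ this follows from \eqref{crit}. Let $\sN=\varpi(\C_0^\uu(\hh\HH))''\subset L^\infty(\hh\GG)$. This is the $\sigma$-weak closure of the set of all $v(\theta)$. Functionals vanishing on $\sN$ lie in $I$, so $I^\perp\subset\sN$. The space $\cJ$ is invariant under both operations in \eqref{transl}. Hence $I^\perp$ is a $\sigma$-weakly closed two-sided ideal of $\sN$, and $I^\perp=z\sN$ for a central projection $z\in\sN$. Our hypothesis says that $z\ne1$.

We have $\cC_V\cJ\subset\cJ$. For $\C_0(\HH)$ this holds because coefficients are multipliers, and for $\cA_\HH$ it follows from the second formula in \eqref{pent}. Take $\zeta\in(1-z)\sH$ and $\xi\in\sH$. Then $\omega_{\zeta,\zeta}\in I$, so by \eqref{prod} the functional $\omega''$ built from $\omega_{\xi,\xi}$ and $\omega_{\zeta,\zeta}$ lies in $I$. Therefore
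\[
0=\omega''(z)=\|(1\tens z)W(\xi\tens\zeta)\|^2.
\]
Thus $(1-z)\sH$ is invariant under $\C_0(\GG)$, and $z$ commutes with $\C_0(\GG)$. By \eqref{triv} we get $z=0$, so $I=\B(\sH)_*$.
\end{proof}

\begin{lemma}\label{modular}
There is a strongly continuous unitary group $(u_t)$ on $\sH$, commuting with $(Q^{2is})$, such that
\[
\tau_t(c_{\alpha,\beta})=c_{Q^{2it}\alpha,Q^{2it}\beta},\qquad\sigma_t(c_{\alpha,\beta})=c_{u_t\alpha,Q^{2it}\beta}.
\]
In particular $\cC_V$ is invariant under $E_r$ and $D_r$.
\end{lemma}

\begin{proof}
The first formula is \eqref{tauV}. Put $V'=(\id\tens\sigma_t)V$ and $V''=(\id\tens\tau_t)V$. Then $V''$ is a representation, and $(\id\tens\Delta)V'=V'_{12}V''_{13}$ by (H4). So $Z=V'V''^*$ satisfies $(\id\tens\Delta)Z=Z_{12}$, and (W4) gives $Z\in\B(\sH)\tens1$. Together with \eqref{tauV} this shows that
\[
(\id\tens\sigma_t)V=(u_t^*\tens1)V(Q^{2it}\tens1)
\]
for a unique unitary $u_t$. This formula shows that $u_t$ depends strongly continuously on $t$. The group law and the commutation with $Q^{2is}$ follow from uniqueness, since $\sigma$ is a group commuting with $\tau$. For the last claim, integrate the corresponding norm continuous families of functionals in $\B(\sH)_*$.
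\end{proof}

The next lemma provides the substitute for a measure dominated by one of its own convolutions. It holds for every homomorphism.

\begin{lemma}\label{dom}
There are a unit vector $\xi\in\sH$ and an element $b\in\cC_V\cap\D(\sigma_{i/2})$ such that the map $\Phi(x)=E_1(xb)$ on $L^\infty(\HH)$ has the following property. If $\rho\in L^1(\HH)$ and $v(\rho)\ge0$, then
\begin{equation}\label{domeq}
0\le\rho(c_{\xi,\xi})\le\rho\bigl(\Phi^n(c_{\xi,\xi})\bigr),\qquad n\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sE\subset\sH$ be the dense subspace of vectors with compact spectral support both for $\log Q$ and for the generator of $(u_t)$. Then $Q^{-1}\sE=\sE$. By Lemma \ref{modular}, $c_{\beta,\beta}\in\D(\sigma_{i/2})$ for $\beta\in\sE$. Put
\[
B=\int g_1(t)Q^{2it}\,dt=\exp\bigl(-(\log Q)^2\bigr).
\]
The operator $BQ$ extends to a bounded operator with dense range. By Lemma \ref{HS} the operators $BT_{\alpha,\beta}=BQK_{\alpha,\beta}$ with $\beta\in\sE$ span a dense subspace of the Hilbert--Schmidt class. This subspace contains an operator $X$ with $\Tr(X^2)\ne0$, and by Lidskii's theorem $X$ has a non-zero eigenvalue. After rescaling we obtain
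\[
X=BT,\qquad T=\sum_{j=1}^mT_{\alpha_j,\beta_j},\qquad\beta_j\in\sE,\qquad\sum_j\|\alpha_j\|^2\le1,
\]
and a unit vector $\xi$ with $X\xi=\xi$. Put $b=\sum_jc_{\beta_j,\beta_j}$.

Suppose that $F=v(\rho)\ge0$ and let $\zeta\in\sH$. The Cauchy--Schwarz inequality and \eqref{pent} give
\[
\|F^{1/2}T\zeta\|^2\le\sum_j\|(1\tens F^{1/2})W(\zeta\tens\beta_j)\|^2=\sum_j\rho(c_{\zeta,\zeta}c_{\beta_j,\beta_j})=\rho(c_{\zeta,\zeta}b).
\]
In other words, $T^*v(\rho)T\le v(\rho(\cdot\,b))$. By convexity and \eqref{tauV},
\[
Bv(\rho)B\le\int g_1(t)Q^{-2it}v(\rho)Q^{2it}\,dt=v(\rho\circ E_1).
\]
Applying the first inequality to $\rho\circ E_1$, we get $0\le X^*v(\rho)X\le v(\rho\circ\Phi)$. By induction $(X^n)^*v(\rho)X^n\le v(\rho\circ\Phi^n)$. Evaluating at $\xi$ yields \eqref{domeq}.
\end{proof}

We now use vanishing at infinity to approximate coefficients by square integrable elements at a controlled rate.

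\begin{lemma}\label{approx}
Assume that $\cC_V\subset\C_0(\HH)$ and let $\xi$ be as in Lemma \ref{dom}. There is $L\ge1$ with the following property. For every $r>0$ and every unit vector $\zeta\in\sH$ we can write $D_rE_r(c_{\xi,\zeta})=\sum_{n\ge1}z_n$, where $z_n\in\fN\cap\D(\sigma_{i/2})$ and
\begin{equation}\label{pieces}
\|z_n\|\le C2^{-n},\qquad\|\sigma_{i/2}(z_n)\|\le C2^{-n},\qquad\|z_n\|_2\le CL^n.
\end{equation}
The constant $C$ may depend on $r$, but $L$ does not.
\end{lemma}

\begin{proof}
Since $b\in\C_0(\HH)$, by (H1) we can write $b=b_1+b_2$ with $b_1\in\fN$ and $\|b_2\|\le\frac14$. Let $\Phi_j(x)=E_1(xb_j)$. Then $\|\Phi_2\|\le\frac14$. By (H2) the map $\Phi_1$ is bounded from $L^\infty(\HH)$ to $(\fN,\|\cdot\|_2)$, and $\Phi$ is bounded on $(\fN,\|\cdot\|_2)$. The identity
\[
\Phi^n=\Phi_2^n+\sum_{j=0}^{n-1}\Phi^{n-1-j}\circ\Phi_1\circ\Phi_2^j
\]
therefore gives $L_0\ge1$ such that, for each $n$, the element $\Phi^n(c_{\xi,\xi})$ is a sum of two terms. One has norm at most $4^{-n}$. The other lies in $\fN$ and has $\|\cdot\|_2$-norm at most $L_0^n$. By \eqref{domeq},
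\begin{equation}\label{pos}
\rho(c_{\xi,\xi})\le L_0^n\|\rho\|_{(2)}+4^{-n}\|\rho\|\qquad\text{whenever }v(\rho)\ge0.
\end{equation}
Put $L=2L_0$ and fix $r$ and $\zeta$. Below, $C_1$ depends only on $r$.

Take $\theta\in L^1(\HH)$ with $\|\theta\|_{(2)}<\infty$. Let $\vartheta=\theta\circ E_r$ and $\rho=(\vartheta\tens\vartheta^\sharp)\circ\Delta$. By \eqref{sharp} we have $v(\rho)=v(\vartheta)v(\vartheta)^*\ge0$. By (H3) and \eqref{gauss},
\[
\|\rho\|_{(2)}\le\|\vartheta\|_{(2)}\|\vartheta^\sharp\|\le C_1^2\|\theta\|_{(2)}\|\theta\|,\qquad\|\rho\|\le C_1^2\|\theta\|^2.
\]
Hence \eqref{pos} gives
\[
|\theta(E_r(c_{\xi,\zeta}))|^2=|\is{\xi}{v(\vartheta)\zeta}|^2\le\|v(\vartheta)^*\xi\|^2=\rho(c_{\xi,\xi})\le C_1^2\bigl(L_0^n\|\theta\|_{(2)}\|\theta\|+4^{-n}\|\theta\|^2\bigr).
\]
It follows that for all $\theta\in L^1(\HH)$ and $n\ge1$,
\begin{equation}\label{dual}
|\theta(E_r(c_{\xi,\zeta}))|\le C_1L^n\|\theta\|_{(2)}+C_12^{-n}\|\theta\|.
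\end{equation}

Consider the set
\[
\{x+y\mid x\in\fN,\ \|x\|_2\le C_1L^n,\ \|y\|\le C_12^{-n}\}.
\]
It is absolutely convex. It is $\sigma$-weakly closed, being the sum of a closed set and a compact one. The supremum of $|\theta|$ over it is the right-hand side of \eqref{dual}. By the Hahn--Banach theorem this set contains $E_r(c_{\xi,\zeta})$; write $E_r(c_{\xi,\zeta})=x_n+y_n$ accordingly. Put $z_1=D_r(x_1)$ and
\[
z_n=D_r(x_n-x_{n-1})=D_r(y_{n-1}-y_n),\qquad n\ge2.
\]
The series $\sum z_n$ converges in norm to $D_rE_r(c_{\xi,\zeta})$, and \eqref{pieces} follows from \eqref{gauss}.
\end{proof}

\begin{theorem}\label{coef}
If $\cC_V$ contains a non-zero element of $\C_0(\HH)$, then $\cC_V\subset\cA_\HH$.
\end{theorem}

\begin{proof}
By Proposition \ref{dich} we have $\cC_V\subset\C_0(\HH)$. Take $\xi$ and $L$ from Lemma \ref{approx}, and choose $k$ with $2^k>2L$. If $(e_j)$ is an orthonormal basis of $\sH$, then $\sum_jc_{\xi,e_j}c_{\xi,e_j}^*=1$. So for every $y\ne0$ some product $yc_{\xi,e_j}$ is non-zero. By induction there are unit vectors $\zeta_1,\dots,\zeta_k$ with $c_{\xi,\zeta_1}\cdots c_{\xi,\zeta_k}\ne0$. Multiplication is strongly continuous on bounded sets. Hence, for $r$ large enough,
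\[
z=D_rE_r(c_{\xi,\zeta_1})\cdots D_rE_r(c_{\xi,\zeta_k})\ne0.
\]
By Lemma \ref{modular} and \eqref{prod}, $z\in\cC_V$.

Expand the $j$-th factor as $\sum_nz^{(j)}_n$ according to Lemma \ref{approx}. Given $n_1,\dots,n_k$, let $N$ be their sum and let $n_j$ be the smallest of them. We apply (H2) with the norm $\|\cdot\|_2$ on the $j$-th factor:
\[
\bigl\|z^{(1)}_{n_1}\cdots z^{(k)}_{n_k}\bigr\|_2\le C^k(2L)^{n_j}2^{-N}\le C^k\Bigl(\tfrac12(2L)^{1/k}\Bigr)^N.
\]
The right-hand side is summable over $n_1,\dots,n_k$. The expansion of $z$ converges in norm, so $z\in\fN$ by (H1).

Since $\Delta(z)\ne0$, there is $\theta\in L^1(\HH)$ with $\|\theta\|_{(2)}<\infty$ and $z'=(\theta\tens\id)\Delta(z)\ne0$. By \eqref{transl}, $z'\in\cC_V$. Choose $\alpha\in L^2(\HH)$ with $\theta(x)=\is{\alpha}{\eta(x)}$ for $x\in\fN$. Then (H3) gives
\[
z'=(\omega_{\alpha,\eta(z)}\tens\id)W^\HH\in\cA_\HH.
\]
A second application of Proposition \ref{dich} completes the proof.
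\end{proof}

\section{Closed quantum subgroups}\label{Sub}

We keep the notation of Subsection \ref{hom}. We first recall the two definitions, see \cite[Definitions 3.1 and 3.2]{DKSS}.

\begin{definition}
A homomorphism from $\HH$ to $\GG$ makes $\HH$ a \emph{closed quantum subgroup in the sense of Vaes} if there is an injective normal $*$-homomorphism $\gamma\colon L^\infty(\hh\HH)\to L^\infty(\hh\GG)$ with $\gamma\circ\Lambda_{\hh\HH}=\Lambda_{\hh\GG}\circ\hh\pi$.
\end{definition}

\begin{definition}
A homomorphism from $\HH$ to $\GG$ makes $\HH$ a \emph{closed quantum subgroup in the sense of Woronowicz} if its bicharacter generates $\C_0(\HH)$. By \cite[Theorem 3.6]{DKSS} this holds if and only if the norm closure of $\cC_V$ is $\C_0(\HH)$, and if and only if $\pi(\C_0^\uu(\GG))=\C_0^\uu(\HH)$.
\end{definition}

For classical groups, condition (1) of the next theorem says that the homomorphism is a proper map.

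\begin{theorem}\label{proper}
For a homomorphism of locally compact quantum groups from $\HH$ to $\GG$ the following are equivalent:
\begin{enumerate}
\item $\pi(\C_0^\uu(\GG))\subset\C_0^\uu(\HH)$;
\item $\cC_V\subset\C_0(\HH)$;
\item $\cC_V\cap\C_0(\HH)\ne\{0\}$;
\item $\cC_V\subset\cA_\HH$;
\item there is a normal unital $*$-homomorphism $\gamma\colon L^\infty(\hh\HH)\to L^\infty(\hh\GG)$ with $\gamma\circ\Lambda_{\hh\HH}=\Lambda_{\hh\GG}\circ\hh\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are immediate, and (3)$\Rightarrow$(4) is Theorem \ref{coef}.

(4)$\Rightarrow$(5). By \eqref{crit} there is a contraction $\gamma_*\colon L^1(\hh\GG)\to L^1(\hh\HH)$ with $\gamma_*(\omega)\circ\Lambda_{\hh\HH}=\omega\circ\varpi$. Its adjoint $\gamma$ is normal and satisfies $\gamma\circ\Lambda_{\hh\HH}=\varpi$. So $\gamma$ restricts to a non-degenerate representation of $\C_0(\hh\HH)$, and is therefore a unital $*$-homomorphism.

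(5)$\Rightarrow$(1). For $\omega\in L^1(\hh\GG)$ we have
\[
\pi\bigl((\omega\circ\Lambda_{\hh\GG}\tens\id)\WW^\GG\bigr)=(\omega\circ\gamma\circ\Lambda_{\hh\HH}\tens\id)\WW^\HH\in\C_0^\uu(\HH).
\]
The arguments of $\pi$ on the left are dense in $\C_0^\uu(\GG)$.
\end{proof}

We can now prove the main result. In it, the implication (1)$\Rightarrow$(3) and the equivalence of (1) and (2) are due to \cite[Theorems 3.4, 3.5 and 3.7]{DKSS}.

\begin{theorem}\label{main}
For a homomorphism of locally compact quantum groups from $\HH$ to $\GG$ the following are equivalent:
\begin{enumerate}
\item $\HH$ is a closed quantum subgroup of $\GG$ in the sense of Vaes;
\item $\cC_V=\cA_\HH$;
\item $\HH$ is a closed quantum subgroup of $\GG$ in the sense of Woronowicz;
\item $\cC_V$ is $\sigma$-weakly dense in $L^\infty(\HH)$ and contains a non-zero element of $\C_0(\HH)$.
\end{enumerate}
\end{theorem}

\begin{proof}
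If (1) holds, then $V=(\gamma\tens\id)W^\HH$ and the preadjoint of $\gamma$ is onto, which gives (2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are clear.

(4)$\Rightarrow$(1). Theorem \ref{proper} provides a normal unital $\gamma$ with $V=(\gamma\tens\id)W^\HH$. It remains to show that $\gamma$ is injective. For $y\in L^\infty(\hh\HH)$ we have
\begin{equation}\label{inter}
(\gamma\tens\gamma)\bigl((W^\HH)^*(1\tens y)W^\HH\bigr)=(W^\GG)^*(1\tens\gamma(y))W^\GG.
\end{equation}
Indeed, for $y=(\id\tens\theta)W^\HH$ both sides equal $(\id\tens\id\tens\theta)(V_{13}V_{23})$, and such $y$ are $\sigma$-weakly dense.

Write $\ker\gamma=zL^\infty(\hh\HH)$ with a central projection $z$, and consider
\[
(\gamma\tens\id)\bigl((W^\HH)^*(1\tens z)W^\HH\bigr)=V^*(1\tens z)V.
\]
By \eqref{inter} this projection lies in the kernel of $\id\tens\gamma$, so it is dominated by $1\tens z$. Hence $(1\tens z)V(1\tens(1-z))=0$, that is, $z\,\cC_V(1-z)=\{0\}$. By density, $zL^\infty(\HH)(1-z)=\{0\}$. So $z$ commutes with $L^\infty(\HH)$ and is a scalar by \eqref{triv}. As $\gamma$ is unital, $z=0$.
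\end{proof}

\begin{remark}
Condition (2) of Theorem \ref{main} is the quantum Herz restriction theorem of \cite[Remark 3.8]{DKSS}, which thus holds for all Woronowicz-closed subgroups. Vaes-closed subgroups act integrably \cite{KKS}, so the integrability hypothesis of that paper is automatically satisfied by every Woronowicz-closed subgroup.
\end{remark}

\begin{remark}
In Theorem \ref{proper}(3) one cannot replace a coefficient by the image of an arbitrary element of $\C_0^\uu(\GG)$. Let $\Gamma$ be an infinite residually finite group with property (T), and let $K$ be its profinite completion. Take $\GG=\hh\Gamma$, $\HH=\hh K$ and the canonical morphism $\pi\colon\C^*(\Gamma)\to\M(\C^*(K))$. Since $\Gamma$ is dense in $K$, the map $\pi$ sends the Kazhdan projection to the Haar projection of $K$. This is a non-zero element of $\C^*(K)$. However $\pi(1)=1\notin\C^*(K)$.
\end{remark}

\section{Quantum groups defined by multiplicative unitaries}\label{Haar}

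The proof of Theorem \ref{coef} used the Haar weight of $\HH$ in an essential way. In this section we show that assuming its existence is no restriction. As in \cite{mu,SW1}, the underlying Hilbert space is separable.

\begin{theorem}\label{haar}
Let $W$ be a modular multiplicative unitary, and let $\sA$, $\sM$ and $\Delta$ be as in {\rm(W1)}. Then $\sM$ carries a right invariant and a left invariant normal semifinite faithful weight. Thus $(\sM,\Delta)$ is a locally compact quantum group $\GG$ in the sense of Kustermans and Vaes. Moreover $\sA=\C_0(\GG)$.
\end{theorem}

By \cite[Section 3]{SW1} there is a manageable multiplicative unitary with the same $\sA$, $\sM$ and $\Delta$. We therefore assume that $W$ is manageable and use the notation of Subsection \ref{MU}. We will first construct an invariant weight on the amplification
\[
\cM=\B(\overline\sH)\vtens\sM,
\]
and then compress it to $\sM$ by means of modular theory. The following lemma is standard (cf.~\cite[Section VII.2]{Tak}), and we include the argument for completeness.

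\begin{lemma}\label{weight}
Let $\delta$ be a normal unital representation of $\cM$ on a Hilbert space $\sK$, and let $\fN\subset\cM$ be a $\sigma$-weakly dense left ideal. Let $\eta\colon\fN\to\sK$ be a linear map with $\eta(XY)=\delta(X)\eta(Y)$ for $X\in\cM$ and $Y\in\fN$. Suppose that the graph of $\eta$ is closed for the product of the $\sigma$-weak and weak topologies. Then there is a normal semifinite weight $\Psi$ on $\cM$ such that $\Psi(Y^*Y)=\|\eta(Y)\|^2$ for $Y\in\fN$, and $\Psi(Y^*Y)=\infty$ otherwise.
\end{lemma}

\begin{proof}
By polar decomposition, $Y\in\fN$ if and only if $|Y|\in\fN$, and then $\|\eta(Y)\|=\|\eta(|Y|)\|$. So $\Psi$ is well defined on $\cM_+$. Given $a_1,a_2\ge0$, put $d=(a_1+a_2)^{1/2}$. There are $w_j\in\cM$ with $a_j^{1/2}=w_jd$ such that $w_1^*w_1+w_2^*w_2$ is the support of $d$. Then $d=w_1^*a_1^{1/2}+w_2^*a_2^{1/2}$, and additivity follows. Suppose that $a_\lambda\uparrow a$ and $m=\sup\Psi(a_\lambda)<\infty$. Then $a_\lambda^{1/2}\to a^{1/2}$ $\sigma$-weakly, and a subnet of $\eta(a_\lambda^{1/2})$ converges weakly. Closedness of the graph gives $\Psi(a)\le m$.
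\end{proof}

Let $\sK=\overline\sH\tens\sH\tens\sH$. We regard $\delta=\id\tens\Delta$ both as a map $\cM\to\cM\vtens\sM$ and as a representation of $\cM$ on $\sK$. For $\phi\in\sM_*$ put
\[
C_\phi=(\id\tens\phi)\circ\delta\colon\cM\to\cM,\qquad w(\phi)=(\id\tens\phi)W\in\B(\sH).
\]
We write $w(\phi)_3$ for $w(\phi)$ acting on the last factor of $\sK$.

\begin{proposition}\label{graph}
There is a non-zero map $\eta\colon\fN\to\sK$ satisfying the hypotheses of Lemma \ref{weight} such that $C_\phi(\fN)\subset\fN$ and
\begin{equation}\label{cov}
\eta(C_\phi(Y))=w(\phi)_3\,\eta(Y),\qquad Y\in\fN,\ \phi\in\sM_*.
\end{equation}
\end{proposition}

\begin{proof}
Fix a unit vector $e\in\sH$. For $\xi\in\sH$ and $\alpha\in\D(Q)$ put
\[
Y_{\xi,\alpha}=\bigl(|\bar\xi\rangle\langle\overline{Q\alpha}|\tens1\bigr)\Wt.
\]
By (W3) this is an element of $\cM$. Let $\Gamma\subset\cM\times\sK$ be the linear span of the pairs
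\begin{equation}\label{gens}
\bigl(XY_{\xi,\alpha},\ \delta(X)(\bar\xi\tens e\tens\alpha)\bigr),\qquad X\in\cM,\ \xi\in\sH,\ \alpha\in\D(Q),
\end{equation}
closed in the product of the $\sigma$-weak and weak topologies. It is invariant under the maps $(Y,\zeta)\mapsto(XY,\delta(X)\zeta)$ for $X\in\cM$.

We first show that $\Gamma$ is a graph. Let $\beta\in\D(Q^{-1})$. The operator $K_{e,\beta}^*$ is Hilbert--Schmidt by Lemma \ref{HS}. So there is $s_\beta\in\overline\sH\tens\sH$ with $(\langle\bar\xi|\tens1)s_\beta=K_{e,\beta}^*\xi$ for all $\xi\in\sH$. We claim that
\begin{equation}\label{closable}
(1\tens1\tens\langle\beta|)W_{23}^*\,\zeta=Y\Wt^*s_\beta,\qquad(Y,\zeta)\in\Gamma.
\end{equation}
By continuity it suffices to check this on the pairs \eqref{gens}. Since $W_{23}^*\delta(X)=X_{12}W_{23}^*$, the left-hand side equals $X(\bar\xi\tens T_{e,\beta}^*\alpha)$. The right-hand side equals $X(\bar\xi\tens K_{e,\beta}^*Q\alpha)$. These agree by Lemma \ref{HS}.

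By \eqref{closable}, $(0,\zeta)\in\Gamma$ forces $\zeta=0$. Thus $\Gamma$ is the graph of a map $\eta$, which is non-zero by \eqref{gens}. Its domain $\fN$ is a left ideal. It is $\sigma$-weakly dense, because $Q$ has dense range and $\Wt$ is a unitary in $\cM$.

It remains to prove \eqref{cov}. Let $\phi=\omega_{\beta',\beta}$ with $\beta'\in\D(Q^{-1})$ and $\beta\in\D(Q)$. Since $W$ commutes with $Q\tens Q$, the operator $w(\phi)$ preserves $\D(Q)$. From $(\id\tens\Delta)W=W_{12}W_{13}$ we get, for $\zeta\in\D(Q)$,
\[
(\id\tens\phi)\Delta\bigl((\omega_{Q\zeta,\alpha}\tens\id)W\bigr)=(\omega_{Q\zeta,w(\phi)\alpha}\tens\id)W.
\]
By (W3) this means that $C_\phi(Y_{\xi,\alpha})=Y_{\xi,w(\phi)\alpha}$. So \eqref{cov} holds for $Y=Y_{\xi,\alpha}$ and these $\phi$. They span a dense subspace of $\sM_*$ and $\Gamma$ is closed, so \eqref{cov} holds for $Y=Y_{\xi,\alpha}$ and all $\phi$.

Now let $X\in\cM$ and $Y=Y_{\xi,\alpha}$, and let $(e_j)$ be an orthonormal basis of $\sH$. For $\beta',\beta\in\sH$ we have the $\sigma$-weakly convergent expansions
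\[
C_{\omega_{\beta',\beta}}(XY)=\sum_jC_{\omega_{\beta',e_j}}(X)\,C_{\omega_{e_j,\beta}}(Y),\qquad
w(\omega_{\beta',\beta})_3\,\delta(X)=\sum_j\delta\bigl(C_{\omega_{\beta',e_j}}(X)\bigr)\,w(\omega_{e_j,\beta})_3.
\]
The second is a slice of the identity $W_{34}\,\delta(X)_{123}=\bigl((\delta\tens\id)\delta(X)\bigr)W_{34}$. Together they give \eqref{cov} for $XY$. By linearity and continuity, \eqref{cov} holds on all of $\fN$.
\end{proof}

Let $\Psi$ be the weight obtained from Proposition \ref{graph} and Lemma \ref{weight}. The proof of the next lemma follows \cite[Lemma 6.4]{KV}, see also \cite[Lemma 3.1]{KKS}.

\begin{lemma}\label{support}
There is a non-zero closed subspace $\sH_1\subset\overline\sH$ such that $\Psi$ restricts to a normal semifinite faithful weight on $\cM_1=\B(\sH_1)\vtens\sM$.
\end{lemma}

\begin{proof}
The kernel of $\eta$ is a $\sigma$-weakly closed left ideal, so it equals $\cM q$ for a projection $q\ne1$. By \eqref{cov} it is invariant under all $C_\phi$. Hence $\delta(q)\le q\tens1$, that is, $(1-q_{12})W_{23}q_{12}=0$. So the range of $q$ is invariant under $1\tens\hh\sA$. Since $\hh\sA$ is self-adjoint, $q_{12}$ commutes with $W_{23}$, and $\delta(q)=q\tens1$. By (W4), $1-q=p\tens1$ for a non-zero projection $p$. Let $\sH_1$ be its range.

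The weight $\Psi$ is faithful on $\cM_1=(1-q)\cM(1-q)$. As $\fN q\subset\ker\eta\subset\fN$, we have $(1-q)\fN(1-q)\subset\fN$. So $\Psi$ is semifinite on $\cM_1$.
\end{proof}

Let $\sigma^\Psi$ be the modular group of this restriction. The next computation is the usual one for invariant weights, compare \cite{KV,Vimpl}. It uses only \eqref{cov} and the antipode.

\begin{lemma}\label{KMS}
On $\cM_1$ we have $\delta\circ\sigma_t^\Psi=(\sigma_t^\Psi\tens\tau_t)\circ\delta$. Consequently $\sigma^\Psi$ preserves $\B(\sH_1)\tens1$.
\end{lemma}

\begin{proof}
Put $\fN_1=\fN\cap\cM_1$. The closure $\sK_1$ of $\eta(\fN_1)$ is the GNS space of the restricted weight. By \eqref{cov} it is invariant under all $w(\phi)_3$; let $u(\phi)$ denote the restriction. By \eqref{sharp}, $u(\phi)^*=u(\phi^\sharp)$ for entire $\phi$.

Let $S$ be the closure of $\eta(Y)\mapsto\eta(Y^*)$ for $Y\in\fN_1\cap\fN_1^*$, and let $\nabla=S^*S$. Since $C_\phi(Y)^*=C_{\bar\phi}(Y^*)$, we have
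\[
u(\bar\phi)S\subset Su(\phi).
\]
Taking adjoints gives $u(\chi^\sharp)S^*\subset S^*u((\bar\chi)^\sharp)$ for entire $\chi$. For entire $\phi$, the choice $\chi=(\bar\phi)_{-i/2}\circ R$ yields $\chi^\sharp=\phi_i$ and $(\bar\chi)^\sharp=\bar\phi$. Therefore
\[
u(\phi_i)\nabla\subset S^*u(\bar\phi)S\subset\nabla u(\phi).
\]

Let $\zeta,\zeta'\in\sK_1$ have compact spectral support for $\log\nabla$. The entire function
\[
z\longmapsto\is{\nabla^{-i\bar z}\zeta'}{u(\phi_z)\nabla^{-iz}\zeta}
\]
is bounded on horizontal strips. By the last inclusion, applied to $\phi_z$, it has period $i$. So it is constant, and $\nabla^{it}u(\phi\circ\tau_t)=u(\phi)\nabla^{it}$.

Since $\eta$ is injective on $\fN_1$, formula \eqref{cov} now gives $\sigma_t^\Psi\circ C_{\phi\circ\tau_t}=C_\phi\circ\sigma_t^\Psi$ on $\fN_1$. By density this holds on $\cM_1$ and for all $\phi$, which is the first assertion. The second follows because, by (W4), $\B(\sH_1)\tens1=\{Y\in\cM_1\mid\delta(Y)=Y\tens1\}$.
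\end{proof}

\begin{proof}[Proof of Theorem \ref{haar}]
By Lemma \ref{KMS}, $\sigma^\Psi$ restricts to a $\sigma$-weakly continuous one-parameter automorphism group of $\B(\sH_1)$. Such a group is implemented by a strongly continuous unitary group. Let $f$ be the rank one projection onto a vector with compact spectral support for its generator. Then $f\tens1$ is entire analytic for $\sigma^\Psi$, so
\[
(f\tens1)\fN_1(f\tens1)\subset\fN_1.
\]
The left-hand side is $\sigma$-weakly dense in $f\tens\sM$. Hence
\[
\psi(x)=\Psi(f\tens x),\qquad x\in\sM_+,
\]
defines a normal semifinite faithful weight on $\sM$.

Let $\psi(x^*x)<\infty$, $Y=f\tens x$ and $\beta\in\sH$. With an orthonormal basis $(e_j)$ of $\sH$ we have
\[
f\tens(\id\tens\omega_{\beta,\beta})\Delta(x^*x)=\sum_jC_{\omega_{e_j,\beta}}(Y)^*C_{\omega_{e_j,\beta}}(Y).
\]
Normality of $\Psi$ and \eqref{cov} give
\[
\psi\bigl((\id\tens\omega_{\beta,\beta})\Delta(x^*x)\bigr)=\sum_j\|w(\omega_{e_j,\beta})_3\,\eta(Y)\|^2=\|W_{34}(\eta(Y)\tens\beta)\|^2=\|\beta\|^2\psi(x^*x).
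\]
Every positive normal functional is a sum of vector functionals, so $\psi$ is right invariant. By (W2) the weight $\psi\circ R$ is left invariant. Thus $(\sM,\Delta)$ is a locally compact quantum group $\GG$ in the sense of \cite{KVvN}.

Finally, $W$ and $W^\GG$ are both representations of $(\sM,\Delta)$, and both implement $\Delta$. If $U$ is one of them and $U'$ is the other, then $U_{13}U'_{23}=U_{12}^*U'_{23}U_{12}$. Slicing the first two legs shows that the closed span of $\sA\C_0(\GG)$ is $\C_0(\GG)$, and that the closed span of $\C_0(\GG)\sA$ is $\sA$. These two spans are adjoint to each other, so $\sA=\C_0(\GG)$.
\end{proof}

By \cite{SW2}, the dual quantum group, the reduced bicharacter, the von Neumann algebras and the universal $\C^*$-algebras depend only on $(\sA,\Delta)$ and not on the multiplicative unitary. The same is therefore true of homomorphisms and of both notions of a closed quantum subgroup. This gives our final result.

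\begin{corollary}
Theorems \ref{proper} and \ref{main} hold for all quantum groups $\GG$ and $\HH$ defined by modular multiplicative unitaries.
\end{corollary}

\end{document}
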